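\documentclass[11pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\MA}{\mathcal{A}}

\newtheorem{mainthm}{\sc Theorem}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}

\title{On systoles of convex three-spheres and the heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a short proof of the theorem of Abbondandolo, Edtmair and Kang that every systole of a uniformly convex three-sphere in $\R^4$ bounds a disk-like global surface of section. The triangles inscribed in a systole have non-negative symplectic area, and this forces the heat equation to deform the systole, through transverse knots, into an ellipse. Hryniewicz's criterion then provides the surface of section.
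\end{abstract}

\section*{Introduction}

\paragraph{The main theorem.} Identify $\R^{2n}$ with $\C^n$, write $J$ for multiplication by $i$, and set
\[
\omega_0(u,v):=\langle Ju,v\rangle, \qquad (\lambda_0)_x(v):=\tfrac12\,\omega_0(x,v).
\]
The \textit{action} of a loop $z:\T=\R/\Z\to\R^{2n}$ is $\MA(z):=\int_z\lambda_0$. By a \textit{convex domain} we mean a compact convex set $X$ with non-empty interior and smooth boundary. It is \textit{uniformly convex} if the second fundamental form of $\partial X$ is everywhere definite. The \textit{characteristics} of $\partial X$ are the oriented integral curves of $J\nu$, where $\nu$ is the outer normal. We denote the least action of a closed characteristic by $\MA_{\min}(X)$, and a closed characteristic with this action is called a \textit{systole}. A systole is not multiply covered, so it is an embedded circle.

Let $n=2$. A \textit{disk-like global surface of section} is an embedded disk in $\partial X$ which is bounded by a closed characteristic, is transverse to the characteristics in its interior, and is met by every other characteristic both in the future and in the past. The aim of this paper is a short proof of the following result, which answered a question of Hofer, Wysocki and Zehnder \cite{hwz98}.

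\begin{mainthm}[Abbondandolo, Edtmair and Kang \cite{aek24}]
\label{main}
If $X\subset\R^4$ is a uniformly convex domain, then each systole of $\partial X$ is the boundary of a disk-like global surface of section.
\end{mainthm}

\paragraph{Consequences concerning symplectic capacities.} In \cite{aek24}, Theorem \ref{main} is combined with Edtmair's embedding theorem \cite{edt24} to show that the cylindrical capacity of a convex body in $\R^4$ equals its minimal action. That deduction uses only the statement of Theorem \ref{main}, so it can equally be based on the proof given here.

\paragraph{Discussion of previous results.} If the origin lies in the interior of $X$, then $\lambda_0$ restricts to a contact form on $\partial X$ whose Reeb orbits are the characteristics. A closed characteristic is then a transverse knot, and it is called a \textit{Hopf orbit} if it is unknotted and has self-linking number $-1$, see \cite[Section 3.5.2]{gei08}. This does not depend on the position of the origin, because moving it deforms the contact structure through contact structures transverse to the knot.

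Hryniewicz \cite{hry14} proved that on the boundary of a uniformly convex domain the closed characteristics which bound disk-like global surfaces of section are exactly the Hopf orbits. The problem that remained was to determine the knot type and the self-linking number of a systole. Hainz's thesis \cite{hai07} settles it under a pinching condition on the principal curvatures. The general solution in \cite{aek24} goes through an isomorphism over $\Z$ between the Morse complex of Clarke's functional and the Floer complex, several neck stretching and gluing arguments, a degree theory for fast pseudoholomorphic planes, and a perturbation to the nondegenerate case. It ends with an application of Hryniewicz's theorem. More recently, Hryniewicz and Salom\~ao \cite{hs26} used sutured embedded contact homology to show, among other things, that in this setting every unknotted closed characteristic is a Hopf orbit.

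Our proof ends with the same application of \cite{hry14}, a theorem which rests on pseudoholomorphic curves. Everything before this last step is replaced by an elementary argument, and no result of \cite{aek24} or \cite{hs26} is used.

The two devices in this argument have precedents. Reordering the velocities of a loop in Clarke's principle is the method of Haim-Kislev \cite[Section 3]{hk19}. Our Lemma \ref{triangle} is an instance of it, and it is closely related to her description of the hyperplanes which cut a systole into two systoles \cite[Section 3]{hk25}. In the plane, the conclusion of that lemma expresses the convexity of a curve. The preservation of convex plane curves by variation diminishing convolutions goes back to P\'olya and Schoenberg \cite{ps58}, see also \cite{msw59}, and the use of alternating solutions of the heat equation on a chamber goes back to Karlin and McGregor \cite{km59}. The contribution of this paper is the observation that these ideas combine to determine the transverse knot type of a systole.

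\paragraph{The uniform convexity assumption.} A smoothed polydisk shows that Theorem \ref{main} is false for general convex domains \cite{aek24}. For such domains, \cite[Corollary 2]{aek24} provides at least one systole which is a Hopf orbit, and \cite[Proposition 7.3]{cog26} deduces from Theorem \ref{main} that every nondegenerate systole is one. Our argument needs neither uniform convexity nor nondegeneracy.

\begin{mainthm}
\label{hopf}
If $X\subset\R^4$ is a convex domain, then every systole of $\partial X$ is a Hopf orbit.
\end{mainthm}

\paragraph{Sketch of the proof of Theorem \ref{main}.} A systole $\gamma$ maximizes the action among the loops with a given value of Clarke's functional, and this functional does not see the order in which the velocities occur. Exchanging two consecutive arcs of $\gamma$ subtracts from the action twice the symplectic area of the triangle formed by their endpoints. Hence all inscribed triangles have non-negative area. If the loop evolves by the linear heat equation, this area solves the heat equation as a function of the three vertices, and it vanishes when two of them collide. So it stays non-negative, and Hopf's boundary lemma shows that the radial projection of the evolving loop to $S^3$ is always a transverse knot. After rescaling, the loop converges to its first harmonic, which is an ellipse in a symplectic plane.

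\paragraph{Structure of the paper.} Section \ref{sec:triangles} contains the inequality for inscribed triangles and Section \ref{sec:heat} the deformation by the heat equation. Both work in every dimension. Theorems \ref{main} and \ref{hopf} are proved in Section \ref{sec:proofs}.

\numberwithin{equation}{section}

\section{Triangles inscribed in a systole}
\label{sec:triangles}

\subsection{Clarke's dual action principle}

Let $X\subset\R^{2n}$ be a convex domain with the origin in its interior. Let $H$ be the positively $2$-homogeneous function which equals $1$ on $\partial X$, and let $H^*(y):=\max_x(\langle x,y\rangle-H(x))$ be its Fenchel conjugate. The function $H^*$ is convex, positively $2$-homogeneous and positive away from the origin. Set
\[
I(z):=\int_\T H^*(-J\dot z)\,dt, \qquad z\in W^{1,2}(\T,\R^{2n}).
\]
Suitably parametrized, the closed characteristics and their multiple covers are the solutions of
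\begin{equation}
\label{ham}
\gamma:\T\to\partial X, \qquad \dot\gamma=T\,J\nabla H(\gamma), \qquad T>0.
\end{equation}
Euler's identity $\langle x,\nabla H(x)\rangle=2H(x)$ gives $H^*(\nabla H(x))=H(x)$, and every solution of \eqref{ham} satisfies
\begin{equation}
\label{values}
\MA(\gamma)=T, \qquad I(\gamma)=T^2.
\end{equation}
The next statement is classical, see \cite{cla79} and \cite[Section 1.5]{hz94}. We include its proof for completeness.

\begin{prop}[Clarke]
\label{clarke}
For every $z\in W^{1,2}(\T,\R^{2n})$ we have $I(z)\geq\MA_{\min}(X)\,\MA(z)$.
\end{prop}

\begin{proof}
Assume first that $X$ is uniformly convex. Then $H^*$ is of class $C^1$ and $\nabla H^*=(\nabla H)^{-1}$. On the space of loops with zero mean, $I$ is coercive and weakly lower semicontinuous, and $\MA$ is weakly continuous. Hence $I$ attains a minimum $\mu>0$ on $\{\MA=1\}$, at some loop $z$. By homogeneity and translation invariance, $I-\mu\MA\geq0$ on all loops, with equality at $z$. Differentiating at $z$, we find
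\[
\int_\T\omega_0\bigl(\nabla H^*(-J\dot z)-\mu z,\dot\zeta\bigr)\,dt=0 \qquad \forall\zeta\in W^{1,2}(\T,\R^{2n}).
\]
Thus $\nabla H^*(-J\dot z)=\mu z+v$ for a constant vector $v$, which means that the non-constant loop $x:=\mu z+v$ solves $\dot x=\mu J\nabla H(x)$. The function $H$ is a positive constant along $x$, so a multiple of $x$ solves \eqref{ham} with $T=\mu$. By \eqref{values}, this gives $\mu\geq\MA_{\min}(X)$, and also $T\geq\mu$ for every solution of \eqref{ham}. Therefore $\mu=\MA_{\min}(X)$.

The general case is needed only for Theorem \ref{hopf}. Apply the above to the uniformly convex domains $X_\epsilon$ defined by $H_\epsilon(x):=H(x)+\epsilon|x|^2$. As $\epsilon\downarrow0$, the functions $H_\epsilon^*\leq H^*$ increase. Hence $\MA_{\min}(X_\epsilon)$ increases to a limit $T_0>0$, and $T_0\leq I(z)/\MA(z)$ whenever $\MA(z)>0$. By the Arzel\`a--Ascoli theorem, a sequence of systoles of $\partial X_\epsilon$ converges to a solution of \eqref{ham} with $T=T_0$. So $T_0\geq\MA_{\min}(X)$.
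\end{proof}

\subsection{Exchanging two arcs}

For a loop $z:\T\to\R^{2n}$, twice the symplectic area of the triangle with vertices $z(a),z(b),z(c)$ is
\begin{equation}
\label{tau}
\begin{split}
\tau_z(a,b,c)&:=\omega_0\bigl(z(b)-z(a),\,z(c)-z(b)\bigr)\\
&\phantom{:}=\omega_0(z(a),z(b))+\omega_0(z(b),z(c))+\omega_0(z(c),z(a)).
\end{split}
\end{equation}
This is an alternating function on $\T^3$, and it does not change if $z$ is translated. The cyclically ordered triples are parametrized by the open convex prism
\[
\Omega:=\{(a,b,c)\in\R^3\mid a<b<c<a+1\}.
\]

\begin{lem}
\label{triangle}
If $\gamma$ is a systole of $\partial X$, parametrized as in \eqref{ham}, then $\tau_\gamma\geq0$ on $\Omega$.
\end{lem}

\begin{proof}
Fix $(a,b,c)\in\Omega$ and set $u:=\gamma(b)-\gamma(a)$ and $v:=\gamma(c)-\gamma(b)$. Exchanging the arcs $\gamma|_{[a,b]}$ and $\gamma|_{[b,c]}$ produces the continuous, piecewise smooth loop
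\[
z(t):=\begin{cases}
\gamma(t+b-a)-u, & a\leq t\leq a+c-b,\\
\gamma(t+b-c)+v, & a+c-b\leq t\leq c,\\
\gamma(t), & c\leq t\leq a+1.
\end{cases}
\]
Since $\dot z$ is a rearrangement of $\dot\gamma$, we have $I(z)=I(\gamma)=T^2$, where $T=\MA_{\min}(X)$. Proposition \ref{clarke} then gives $\MA(z)\leq T=\MA(\gamma)$. On the other hand, translating an arc from $x$ to $y$ by a vector $p$ adds $\frac12\omega_0(p,y-x)$ to the integral of $\lambda_0$ along it. Hence
\[
0\geq\MA(z)-\MA(\gamma)=\tfrac12\omega_0(-u,v)+\tfrac12\omega_0(v,u)=-\tau_\gamma(a,b,c). \qedhere
\]
\end{proof}

\section{Deforming a loop by the heat equation}
\label{sec:heat}

We call a smooth loop $z:\T\to\R^{2n}$ \textit{exposed} if
\begin{equation}
\label{exposed}
\omega_0\bigl(z(b)-z(a),\dot z(b)\bigr)>0 \qquad \text{for all distinct } a,b\in\T.
\end{equation}
The left-hand side is $\partial_c\tau_z(a,b,c)|_{c=b}$. For the ellipse $e_{p,q}(t):=p\cos2\pi t+q\sin2\pi t$ it equals $2\pi\,\omega_0(p,q)\,(1-\cos2\pi(b-a))$, so $e_{p,q}$ is exposed when $\omega_0(p,q)>0$.

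We shall use the strong maximum principle and Hopf's boundary lemma in the following form, see \cite[Chapter 3, Section 3]{pw67}. Let $F\geq0$ be a smooth solution of the heat equation on $[0,\infty)\times\overline\Omega$, and let $s_0>0$.
\begin{itemize}
\item[(a)] If $F(s_0,P)=0$ for some $P\in\Omega$, then $F$ vanishes on $[0,s_0]\times\Omega$.
\item[(b)] If $F>0$ on $(0,\infty)\times\Omega$ and $F(s_0,P)=0$ at a point $P$ in the interior of a face of $\Omega$, then the derivative of $F(s_0,\cdot)$ at $P$ is positive in every direction which is transverse to this face and points into $\Omega$.
\end{itemize}

\begin{prop}
\label{heat}
Let
\[
z(t)=\sum_{k\geq1}\bigl(p_k\cos2\pi kt+q_k\sin2\pi kt\bigr)
\]
be a smooth loop in $\R^{2n}$ with zero mean, such that $\MA(z)>0$ and $\tau_z\geq0$ on $\Omega$. Set
\[
z_\rho(t):=e_{p_1,q_1}(t)+\sum_{k\geq2}\rho^{k^2-1}\bigl(p_k\cos2\pi kt+q_k\sin2\pi kt\bigr), \qquad \rho\in[0,1].
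\]
Then $\omega_0(p_1,q_1)>0$, and $z_\rho$ is exposed for every $\rho\in[0,1)$.
\end{prop}

The Fourier coefficients of $z$ decay faster than any power of $k$, so $z_\rho(t)$ is smooth on $[0,1]\times\T$. It is a family of loops with zero mean which joins $z_1=z$ to $z_0=e_{p_1,q_1}$.

\begin{proof}
The function $\tau_z$ does not vanish identically on $\Omega$. Otherwise the left-hand side of \eqref{exposed} would vanish identically, whereas its integral over $\T^2$ is $2\MA(z)>0$.

\medskip
\noindent\textit{The case $0<\rho<1$.} For $s\geq0$, set $u_s:=\rho z_\rho$ with $\rho=e^{-4\pi^2s}$. Then $\partial_su_s=\ddot u_s$ and $u_0=z$. Consider the smooth function
\[
F(s,a,b,c):=\tau_{u_s}(a,b,c).
\]
Each summand in the second line of \eqref{tau} is bilinear in the values of the loop at two different variables. Consequently
\[
\partial_sF=(\partial_a^2+\partial_b^2+\partial_c^2)F.
\]
Moreover, $F(0,\cdot)\geq0$ on $\Omega$, and $F(s,\cdot)=0$ on $\partial\Omega$, where two vertices coincide. Finally, $F$ is invariant under the translation by $(1,1,1)$ in the variables $(a,b,c)$, and the quotient of $\overline\Omega$ by this translation is compact. The weak maximum principle gives $F\geq0$ on $[0,\infty)\times\overline\Omega$. Since $F(0,\cdot)\not\equiv0$, statement (a) shows that $F>0$ on $(0,\infty)\times\Omega$.

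Now let $s>0$ and $a<b<a+1$. Near the point $(a,b,b)$, the prism $\Omega$ coincides with the half-space $\{c>b\}$. By (b),
\[
0<\partial_cF(s,a,b,c)|_{c=b}=\omega_0\bigl(u_s(b)-u_s(a),\dot u_s(b)\bigr).
\]
So $u_s$ is exposed, and hence so is $z_\rho$.

\medskip
\noindent\textit{The case $\rho=0$.} It is enough to show that $\omega_0(p_1,q_1)>0$. The function
\[
\begin{split}
\sigma(a,b,c)&:=\sin2\pi(b-a)+\sin2\pi(c-b)+\sin2\pi(a-c)\\
&\phantom{:}=4\sin\pi(b-a)\,\sin\pi(c-b)\,\sin\pi(c-a)
\end{split}
\]
is alternating on $\T^3$ and positive on $\Omega$. Every point of $\T^3$ is represented in $\overline\Omega$ after a permutation of its coordinates. Hence the symmetric function $\tau_z\sigma$ is non-negative on $\T^3$ and not identically zero. Therefore
\[
\begin{split}
0<\int_{\T^3}\tau_z\,\sigma
&=3\int_{\T^3}\tau_z(a,b,c)\sin2\pi(b-a)\,da\,db\,dc\\
&=3\int_{\T^2}\omega_0(z(a),z(b))\sin2\pi(b-a)\,da\,db=\tfrac32\,\omega_0(p_1,q_1).
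\end{split}
\]
The first equality follows from cyclic symmetry. The second holds because each of the other two summands of $\tau_z$ is independent of $a$ or of $b$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{hopf}}
\label{sec:proofs}

We now take $n=2$ and equip the unit sphere $S^3$ with the contact structure $\ker\lambda_0|_{S^3}$. The radial projection $\Pi(x):=x/|x|$ satisfies $\Pi^*\lambda_0=|x|^{-2}\lambda_0$.

\begin{lem}
\label{knot}
If $z:\T\to\R^4$ is exposed and has zero mean, then $z$ avoids the origin and $\Pi\circ z$ is a positively transverse knot in $S^3$.
\end{lem}

\begin{proof}
Integrating \eqref{exposed} in $a$ gives $\omega_0(z(b),\dot z(b))>0$ for every $b$. So $z$ avoids the origin and $\Pi\circ z$ is a positively transverse immersion. Suppose that $\Pi(z(a))=\Pi(z(b))$ with $a\neq b$. After exchanging $a$ and $b$ if necessary, we have $z(a)=rz(b)$ with $r\geq1$. Then the left-hand side of \eqref{exposed} is $(1-r)\,\omega_0(z(b),\dot z(b))\leq0$, a contradiction.
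\end{proof}

\begin{proof}[Proof of Theorem \ref{hopf}]
Let $\gamma$ be a systole. By Lemma \ref{triangle}, it has a parametrization with $\tau_\gamma\geq0$ on $\Omega$, which we fix from now on.

The mean $m:=\int_\T\gamma\,dt\in X$ is an interior point of $X$. Indeed, if $m\in\partial X$, then the non-positive function $\langle\gamma-m,\nu(m)\rangle$ has zero mean, so $\gamma$ lies in the supporting hyperplane of $X$ at $m$. Then $\nu$ is constant along $\gamma$, so $\dot\gamma$ has constant direction, which is impossible for a loop. Translations change neither $\tau_\gamma$ nor $\MA(\gamma)$, so we may assume that $m=0$.

Now $\Pi$ restricts to a contactomorphism from $(\partial X,\ker\lambda_0|_{\partial X})$ to $S^3$, and it maps $\gamma$ to a positively transverse knot. Apply Proposition \ref{heat} to $z=\gamma$. By Lemma \ref{knot}, the loops $\Pi\circ z_\rho$, $\rho\in[0,1]$, form a transverse isotopy between $\Pi\circ\gamma$ and $\Pi\circ e_{p_1,q_1}$, where $\omega_0(p_1,q_1)>0$.

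The open set $\{(p,q)\mid\omega_0(p,q)>0\}$ is connected, since it is a bundle of half-spaces over $\R^4\setminus\{0\}$. Using Lemma \ref{knot} again, we can therefore extend the transverse isotopy from $\Pi\circ e_{p_1,q_1}$ to the Hopf fiber $t\mapsto(e^{2\pi it},0)$. This fiber is unknotted. Its push-off along the nowhere vanishing section $(w_1,w_2)\mapsto(-\overline w_2,\overline w_1)$ of the contact structure is $t\mapsto\Pi(e^{2\pi it},\epsilon e^{-2\pi it})$, so its self-linking number is $-1$. The knot type and the self-linking number are invariant under transverse isotopy, and we conclude that $\gamma$ is a Hopf orbit.
\end{proof}

Recall that a contact form on $S^3$ is \textit{dynamically convex} if all its periodic Reeb orbits have Conley--Zehnder index at least $3$. We quote two published results.

\begin{thm}[{\cite[Theorem 3.4]{hwz98}}]
\label{hwz}
If $X\subset\R^4$ is a uniformly convex domain with the origin in its interior, then $\lambda_0|_{\partial X}$ is dynamically convex.
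\end{thm}

\begin{thm}[{\cite[Theorem 1.7]{hry14}}]
\label{hry}
A simple periodic Reeb orbit of a dynamically convex contact form on $S^3$, degenerate or not, bounds a disk-like global surface of section if and only if it is unknotted and has self-linking number $-1$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Place the origin in the interior of $X$. By Theorem \ref{hwz}, the contact form $\lambda_0|_{\partial X}$ is dynamically convex. By Theorem \ref{hopf}, each systole is a simple periodic Reeb orbit which is unknotted and has self-linking number $-1$. By Theorem \ref{hry}, it bounds a disk-like global surface of section.
\end{proof}

\begin{thebibliography}{MSW59}

\bibitem[AEK24]{aek24} A.~Abbondandolo, O.~Edtmair and J.~Kang, \emph{On closed characteristics of minimal action on a convex three-sphere}, arXiv:2412.01777.

\bibitem[Cla79]{cla79} F.~H.~Clarke, \emph{A classical variational principle for periodic Hamiltonian trajectories}, Proc. Amer. Math. Soc. \textbf{76} (1979), 186--188.

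\bibitem[Edt24]{edt24} O.~Edtmair, \emph{Disk-like surfaces of section and symplectic capacities}, Geom. Funct. Anal. \textbf{34} (2024), 1399--1459.

\bibitem[Gei08]{gei08} H.~Geiges, \emph{An introduction to contact topology}, Cambridge University Press, 2008.

\bibitem[Hai07]{hai07} S.~Hainz, Ph.D. thesis, Universit\"at Bonn, 2007.

\bibitem[HK19]{hk19} P.~Haim-Kislev, \emph{On the symplectic size of convex polytopes}, Geom. Funct. Anal. \textbf{29} (2019), 440--463.

\bibitem[HK25]{hk25} P.~Haim-Kislev, \emph{Dynamical extensions of Zoll to nonsmooth convex bodies}, arXiv:2511.16644.

\bibitem[HWZ98]{hwz98} H.~Hofer, K.~Wysocki and E.~Zehnder, \emph{The dynamics on three-dimensional strictly convex energy surfaces}, Ann. of Math. (2) \textbf{148} (1998), 197--289.

\bibitem[HZ94]{hz94} H.~Hofer and E.~Zehnder, \emph{Symplectic invariants and Hamiltonian dynamics}, Birkh\"auser, 1994.

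\bibitem[Hry14]{hry14} U.~L.~Hryniewicz, \emph{Systems of global surfaces of section for dynamically convex Reeb flows on the 3-sphere}, J. Symplectic Geom. \textbf{12} (2014), 791--862.

\bibitem[HS26]{hs26} U.~L.~Hryniewicz and P.~Salom\~ao, \emph{Right-handedness on strictly convex energy levels and a conjecture of Ghys}, arXiv:2612.41346.

\bibitem[KM59]{km59} S.~Karlin and J.~McGregor, \emph{Coincidence probabilities}, Pacific J. Math. \textbf{9} (1959), 1141--1164.

\bibitem[MSW59]{msw59} J.~C.~Mairhuber, I.~J.~Schoenberg and R.~E.~Williamson, \emph{On variation diminishing transformations on the circle}, Rend. Circ. Mat. Palermo (2) \textbf{8} (1959), 241--270.

\bibitem[PS58]{ps58} G.~P\'olya and I.~J.~Schoenberg, \emph{Remarks on de la Vall\'ee Poussin means and convex conformal maps of the circle}, Pacific J. Math. \textbf{8} (1958), 295--334.

\bibitem[Pre26]{cog26} \emph{Classification and optimal growth of closed characteristics on star-shaped hypersurfaces in $\R^4$}, preprint, arXiv:2612.48586.

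\bibitem[PW67]{pw67} M.~H.~Protter and H.~F.~Weinberger, \emph{Maximum principles in differential equations}, Prentice-Hall, 1967.

\end{thebibliography}

\end{document}
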